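\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,cite}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bs}[1]{{\boldsymbol #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\title[A sharp threshold in the vanishing viscosity limit]{A sharp threshold in the vanishing viscosity limit for concentrated vortex rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Incompressible viscous flow, vortex rings, concentration-cancellation, renormalized solutions.}
\subjclass{76D17, 76B47, 35Q31.}

\begin{document}

\begin{abstract}
We study incompressible flows with axial symmetry without swirl when the viscosity vanishes, the energy stays bounded, and the initial vorticity converges in $L^1$. The data may contain rings of thickness $\eps$ and circulation $|\log\eps|^{-1/2}$, on which a finite amount of energy concentrates. We prove that if the limiting initial vorticity is in $L^{4/3}$ then the convergence is locally strong and the limit solves the Euler equations. This fails in $L^p$ for every $p<4/3$, even for non-negative vorticities: a thin ring can be trapped inside a larger one, and the limit then solves the Euler equations with a force supported on a circle. Hence Delort's concentration-cancellation theorem does not extend to axisymmetric flows. For the same data the limit depends on the rate at which the viscosity vanishes, and we obtain in this way a continuum of renormalized solutions with the same initial vorticity.
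\end{abstract}

\maketitle

\section{Introduction}
\label{sec:1}

An incompressible flow in $\bb R^3$ which is axisymmetric without swirl is described by a scalar equation in a half-plane, and smooth data give rise to global smooth solutions for any viscosity $\nu\ge 0$, see Refs.~\cite{Lad,UY}. The analogy with planar flows is very close, with one important exception. A concentrated vortex, which in the plane stays at rest, is here a thin ring and propels itself. A ring of unit radius, thickness $\eps$, and circulation $\Gamma$ has speed of order $\Gamma|\log\eps|$ and energy of order $\Gamma^2|\log\eps|$, see Ref.~\cite{Fr70}.

The choice $\Gamma\sim|\log\eps|^{-1}$ gives a finite speed. In this regime the motion of one ring was derived in Refs.~\cite{BCM00,BruMar}, and that of $N$ rings in Refs.~\cite{BCMe,BCMv}. The last of these papers, which is our starting point, treats a joint limit in which $\eps$ and $\nu$ both vanish. A single ring has since been followed for much longer times, see Ref.~\cite{GS24} for the Navier-Stokes equations and Ref.~\cite{GJZ} for the Euler equations. With this choice of $\Gamma$ the energy tends to zero, and the rings leave no trace in the limiting velocity field. The situation changes when $\Gamma\sim|\log\eps|^{-1/2}$, the largest circulation compatible with bounded energy. The vorticity of the ring still vanishes in $L^1$, but a finite energy concentrates on a circle. One must then ask the most basic question about the vanishing viscosity limit, namely whether the limit solves the Euler equations.

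In the plane the answer is positive. Concentrations of this kind were introduced by DiPerna and Majda in Ref.~\cite{DM87}, and Delort proved in Ref.~\cite{De91} that they cancel in the equations. If the energy is locally bounded, and the vorticities are bounded in $L^1$ and either have a sign or are equi-integrable, then every weak limit is a weak solution, see also Refs.~\cite{Maj,VW,Sch}. The initial velocities need not converge strongly for this. In the axisymmetric case, Delort found in Ref.~\cite{De92} that the cancellation is incomplete, so that for non-negative vorticity there is an alternative: either the convergence is strong, or the limit is not a weak solution. Later works exclude concentration when the approximating vorticities are bounded in a space slightly better than $L^1$, see Refs.~\cite{CI,JWY,NS}, or show that it cannot take place on the axis alone, see Ref.~\cite{JX}. As far as we know, no sequence of solutions realizing the second alternative has been found. The obvious candidate fails, because a ring with $\Gamma\sim|\log\eps|^{-1/2}$ has diverging speed and leaves any bounded region at once.

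In this paper we show that the second alternative does occur, and we find the exact integrability which excludes it. We consider solutions with bounded energy whose initial vorticities converge in $L^1$ to some $\omega_0$. If $\omega_0$ is in $L^{4/3}$, then the excess energy disappears instantly from bounded regions and the limit solves the Euler equations. No sign condition and no uniform $L^p$ bound on the approximations are needed. For each $p<4/3$, on the contrary, we construct non-negative data with $\omega_0\in L^p$ for which the concentration persists forever, and the limit is a traveling ring subject to a line tension. For these data the joint limit in $\eps$ and $\nu$ depends on their relative size. It gives a continuum of different solutions of the vorticity equation, all renormalized in the sense of Ref.~\cite{DL} and all issued from $\omega_0$. This non-uniqueness is of a different nature from that of Refs.~\cite{Vis,BCK}, which concern weak solutions of the planar equations and use an external force or convex integration. Our solutions are limits of smooth unforced flows, and not all of them are weak solutions in velocity form.

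The exponent $4/3$ has a simple heuristic explanation. The concentrated energy acts as a tension of order one on the circle which carries it. Suppose that this circle lies at the center of a larger ring, having circulation $m(s)$ within distance $s$. The tension makes the fluid within distance $s$ drift with speed $1/m(s)$, while this fluid revolves with speed $m(s)/s$. If $m(s)^2\gg s$, the drift only displaces the closed streamlines slightly, as in the Shafranov shift of toroidal plasma equilibria, see Ref.~\cite{Sha}, and the thin ring cannot escape. For $m(s)=s^\beta$ this means $\beta<1/2$, and the corresponding vorticity $s^{\beta-2}$ is in $L^p$ exactly for $p<2/(2-\beta)$. We turn this picture into exact traveling waves by a fixed point argument around a radial profile, in the spirit of Ref.~\cite{Fr70}. The new difficulty is to obtain estimates which are uniform over all the scales between $\eps$ and $1$.

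One question is left open. In our examples the initial vorticities converge strongly in $L^1$, but the initial velocities converge only weakly in $L^2$. We do not decide whether a concentration can arise spontaneously from velocities which converge strongly, such as the mollified vortex sheets of Ref.~\cite{De92}. The examples do show that this cannot be ruled out by using only the sign of the vorticity and the bounds on energy, circulation, and impulse.

\section{Notation and main results}
\label{sec:2}

We consider the Navier-Stokes equations with viscosity $\nu\ge 0$,
\begin{equation}
\label{NS}
\partial_t\bs u+(\bs u\cdot\nabla)\bs u=-\nabla\mathsf p+\nu\Delta\bs u\,,\qquad \nabla\cdot\bs u=0\,,
\end{equation}
for a field $\bs u(\bs\xi,t)$, $\bs\xi\in\bb R^3$, of finite energy. In cylindrical coordinates $(z,r,\theta)$ we assume that $\bs u=u_z\bs e_z+u_r\bs e_r$, with $u=(u_z,u_r)$ depending only on $t$ and on $x=(z,r)\in\Pi:=\{r>0\}$. The vorticity is $\omega\bs e_\theta$, with $\omega=\partial_zu_r-\partial_ru_z$. Denoting by $\nabla$ also the gradient in $x$, we have $\nabla\cdot(ru)=0$ and
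\begin{equation}
\label{omeq}
\partial_t\omega+\nabla\cdot(u\,\omega)=\nu\big[\partial_z^2\omega+\partial_r^2\omega+\partial_r(\omega/r)\big]\,.
\end{equation}
Equivalently, $q=\omega/r$ solves
\begin{equation}
\label{qeq}
\partial_tq+u\cdot\nabla q=\nu\Big(\partial_z^2+\partial_r^2+\frac3r\partial_r\Big)q\,.
\end{equation}
We denote by $\|q\|_p$ the norm in $L^p(\Pi,r\,\rmd x)$, so that $\|q\|_1=\|\omega\|_{L^1(\Pi)}$. The velocity is recovered from $\omega$ by
\begin{equation}
\label{BS}
u=\frac1r(\partial_r\Psi,-\partial_z\Psi)\,,\qquad \Psi(x)=\int\!\rmd x'\,S(x,x')\,\omega(x')\,,
\end{equation}
where $-\Delta\Psi+r^{-1}\partial_r\Psi=r\omega$ and
\[
S(x,x')=\frac{\sqrt{rr'}}{2\pi}F\Big(\frac{|x-x'|^2}{rr'}\Big)\,,\qquad F(\kappa)=\int_0^\pi\!\frac{\cos\theta\,\rmd\theta}{\sqrt{\kappa+2(1-\cos\theta)}}\,.
\]

Let $\bs u^n$ be the smooth solution with viscosity $\nu_n\ge0$ and initial vorticity $\omega_0^n\in C_c^\infty(\Pi)$. We always assume that $\nu_n\to0$ and that, for some $\omega_0\in L^1(\Pi)$,
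\begin{equation}
\label{data}
\sup_n\|\bs u^n(0)\|_{L^2(\bb R^3)}<\infty\,,\qquad \lim_{n\to\infty}\|\omega^n_0-\omega_0\|_{L^1(\Pi)}=0\,.
\end{equation}
We set $q_0=\omega_0/r$. We call $\bs u$ a \textit{limit point} if, along a subsequence, $\bs u^n(t)\rightharpoonup\bs u(t)$ weakly in $L^2(\bb R^3)$ for every $t\ge0$. Since the energy does not increase and $\partial_t\bs u^n$ is bounded in $H^{-3}$, every subsequence has a limit point. Any limit point is weakly continuous in time and has initial vorticity $\omega_0$.

A limit point is a \textit{weak solution} of the Euler equations if
\[
\mc E(\bs u,\bs\varphi):=\int\!\rmd t\int\!\rmd\bs\xi\,\big(\bs u\cdot\partial_t\bs\varphi+\bs u\otimes\bs u:\nabla\bs\varphi\big)=0
\]
for every divergence free $\bs\varphi\in C_c^\infty(\bb R^3\times(0,\infty))$. It is a \textit{renormalized solution} if $\|q(t)\|_1$ is bounded and
\[
\int\!\rmd t\int\!\rmd x\,r\,A(q)\,(\partial_t\eta+u\cdot\nabla\eta)+\int\!\rmd x\,r\,A(q_0)\,\eta(\cdot,0)=0
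\]
for every $\eta\in C_c^\infty(\Pi\times[0,\infty))$ and every $A\in C^1(\bb R)$ with $A$ and $A'$ bounded.

Finally, let $\zeta=(0,1)\in\Pi$, let $\mc C$ be the corresponding unit circle in $\bb R^3$, and let $\delta_{\mc C}$ be the arc length measure on $\mc C$. Our main results are the following.

\begin{theorem}
\label{thm:1}
Let $p\in(1,4/3)$. There are a sequence $\eps_n\to0$, a real number $W$, and non-negative vorticities $\omega_0^n\in C_c^\infty(\Pi)$, supported in a fixed compact subset of $\Pi$, which satisfy Eq.~\eqref{data} with $\omega_0\in L^p(\Pi)\cap C^\infty(\Pi\setminus\{\zeta\})$ and have the following properties.

\smallskip\noindent
{\rm(a)} If $0\le\nu_n\le\exp(-\eps_n^{-3})$, the only limit point is the traveling wave $\bs u(\bs\xi,t)=\bs u_0(\bs\xi-Wt\bs e_z)$, where $\bs u_0$ is the velocity generated by $\omega_0$. It satisfies
\begin{equation}
\label{force}
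\partial_t\bs u+\nabla\cdot(\bs u\otimes\bs u)+\nabla\mathsf p=-\pi\,\bs e_r\,\delta_{\mc C+Wt\bs e_z}
\end{equation}
in the sense of distributions, and is not a weak solution of the Euler equations.

\smallskip\noindent
{\rm(b)} If $\nu_n>0$ and $|\log\nu_n|/|\log\eps_n|\to0$, every limit point is a weak solution of the Euler equations.

\smallskip\noindent
{\rm(c)} As the sequence of positive viscosities $\nu_n\to0$ varies, one obtains a continuum of distinct limit points. All of them are renormalized solutions with initial vorticity $\omega_0$ and satisfy $\|q(t)\|_p\le\|q_0\|_p$.
\end{theorem}

\begin{theorem}
\label{thm:2}
Assume Eq.~\eqref{data} and $\|q_0\|_{4/3}<\infty$, with no condition on the sign of the vorticities. Then, for any $\nu_n\to0$, every limit point is a weak solution of the Euler equations, and the corresponding subsequence converges strongly in $L^2_\loc(\bb R^3\times[0,\infty))$.
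\end{theorem}

In Theorem \ref{thm:1} the number $\eps_n$ is, up to a fixed factor, the thickness of the trapped ring. We make no claim that the range of viscosities in item (a) is optimal.

The data of Theorem \ref{thm:1} are steady vortex rings, which are described in Section \ref{sec:3} and constructed in Section \ref{sec:4}. Theorem \ref{thm:2} is proved in Section \ref{sec:5} and Theorem \ref{thm:1} in Section \ref{sec:6}. Two lemmas are postponed to the Appendices.

\section{A thin ring trapped in a singular core}
\label{sec:3}

We use two small parameters. The first one, $\sigma$, is the thickness of the large ring and will be fixed. The second one, $\eps$, is the ratio between the thicknesses of the two rings and will tend to zero. We set
\begin{equation}
\label{var}
y=(y_1,y_2)=\frac{x-\zeta}{\sigma}\,,\quad s=|y|\,,\quad \varrho=\sqrt{s^2+\eps^2}\,,\quad \gamma=|\log\eps|^{-1/2}\,,
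\end{equation}
so that $r=1+\sigma y_2$. We write $\Sigma_R=\{|y|<R\}$ and $\Sigma=\Sigma_6$.

\begin{theorem}
\label{thm:3}
Let $\beta\in(0,1/2)$. There are $\sigma\in(0,1/12)$ and $C>0$ such that, for any $\eps$ small enough, there are a speed $W_\eps$ and a non-negative $\omega_\eps\in C_c^\infty(\Pi)$, supported in $\{s\le5\}$, for which $\omega_\eps(z-W_\eps t,r)$ solves Eq.~\eqref{omeq} with $\nu=0$. They satisfy, together with the velocity $\bs u_\eps$ generated by $\omega_\eps$,
\begin{equation}
\label{ringb}
\omega_\eps\le C\Big(\frac{\gamma\eps^2}{\varrho^4}+s^{\beta-2}\Big)\,,\quad |\nabla\omega_\eps|\le\frac{C\gamma}{\eps^3}\,,\quad |W_\eps|+\|\bs u_\eps\|_{L^2(\bb R^3)}\le C\,.
\end{equation}
Moreover, along a sequence $\eps_n\to0$, we have $W_\eps\to W$, $\omega_\eps\to\omega_0$ in $L^1(\Pi)$ with $\omega_0$ smooth outside $\zeta$, $\bs u_\eps\rightharpoonup\bs u_0$ in $L^2(\bb R^3)$, and
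\begin{equation}
\label{defect}
\bs u_\eps\otimes\bs u_\eps\rightharpoonup\bs u_0\otimes\bs u_0+\pi\,(I-\bs e_\theta\otimes\bs e_\theta)\,\delta_{\mc C}
\end{equation}
in the sense of measures.
\end{theorem}

The strategy of the proof is the following. We start from a radial steady state of the planar Euler equations, which is the sum of a vortex of size $\eps$ and circulation $2\pi\gamma$ and of a vorticity of order $s^{\beta-2}$. The curvature of the ring is a perturbation of size $\sigma$. In agreement with the heuristics of Section \ref{sec:1}, we measure the correction of the velocity in units of the inverse of the enclosed circulation. In this norm the linearized problem is invertible uniformly in $\eps$ (Lemma \ref{lem:lin}). The curvature terms are then admissible because the energy is bounded, and the nonlinear terms are admissible because $\beta<1/2$.

\subsection*{A notation warning} The letter $C$ stands for positive constants, not always the same, which never depend on $\eps$ or $n$. In Sections \ref{sec:4.1}--\ref{sec:4.3} and in Appendix \ref{sec:A} they are also independent of $\sigma$ and of the radius $\delta$ of the fixed point argument, and derivatives are taken with respect to $y$. The parameter $\eps$ is always assumed small enough.

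\section{Proof of Theorem \ref{thm:3}}
\label{sec:4}

\subsection{The radial profile}
\label{sec:4.1}

Let
\[
M=M(\varrho)=\gamma+\varrho^\beta\,,\qquad \alpha=s^2/\varrho^2\in[0,1)\,.
\]
As a function of $y$, the quantity $-\gamma\log\varrho-\varrho^\beta/\beta$ has radial derivative $-\alpha M/s$. Its Laplacian is $-G(\varrho)$, where
\begin{equation}
\label{G}
G(\varrho)=2\gamma\eps^2\varrho^{-4}+\beta\varrho^{\beta-2}+(2-\beta)\eps^2\varrho^{\beta-4}\,.
\end{equation}
Fix a smooth non-increasing function $\chi$, equal to $1$ on $(0,1]$ and to $0$ on $[4,\infty)$, with $|\varrho\chi'(\varrho)|\le1$. This is possible because $\log4>1$. Let $\psi$ be the radial solution of $-\Delta\psi=\chi(\varrho)G(\varrho)$ which equals $-\gamma\log\varrho-\varrho^\beta/\beta$ for $\varrho\le1$, and let $m=-s\,\partial_s\psi$. Then $m$ is non-decreasing, $m=\alpha M$ for $\varrho\le1$, and
\begin{equation}
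\label{m}
C^{-1}\alpha M\le m\le C\alpha M\qquad\forall\,s\le10\,.
\end{equation}

We write $\psi=\hat\psi(\varrho)$, extending $\hat\psi$ to $0<\varrho<\eps$ by the explicit formula. Since $\hat\psi$ is a decreasing diffeomorphism of $(0,\infty)$ onto $\bb R$, the relation
\[
f(\hat\psi(\varrho))=\chi(\varrho)G(\varrho)
\]
defines a smooth, non-negative, non-decreasing function $f$, and $-\Delta\psi=f(\psi)$. For $\eps/2\le\varrho\le10$ we have
\begin{equation}
\label{fb}
C^{-1}\frac M\varrho\le|\hat\psi'(\varrho)|\le C\frac M\varrho\,,\qquad |f^{(j)}(\hat\psi(\varrho))|\le\frac{CM^{1-j}}{\varrho^2}\,,\quad j=0,1,2\,.
\end{equation}
For $\varrho\le1$ this follows from $\hat\psi'=-M/\varrho$, $|\varrho M'|\le M$, and $|\varrho^jG^{(j)}|\le CG\le CM/\varrho^2$. For $1\le\varrho\le10$ all the functions involved converge smoothly as $\eps\to0$, and $\hat\psi'$ stays away from zero.

Let $P=f'(\psi)$ and $Q=s^2P$. These functions are non-negative, vanish for $\varrho\ge4$, and satisfy
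\begin{equation}
\label{Q}
Q\le8\alpha(1-\alpha)+\frac34\alpha\quad\text{if }\varrho\le1\,,\qquad Q\le\frac52\quad\text{if }\varrho\ge1\,.
\end{equation}
Indeed, for $\varrho\le1$ we have $P=-\varrho G'/M$ and, by Eq.~\eqref{G},
\[
-\varrho G'=\frac{8\gamma\eps^2}{\varrho^4}+\beta(2-\beta)\varrho^{\beta-2}+(2-\beta)(4-\beta)\eps^2\varrho^{\beta-4}\le\frac{8\eps^2M}{\varrho^4}+\frac{3M}{4\varrho^2}\,.
\]
For $1\le\varrho\le4$, as $\eps\to0$ the function $Q$ converges uniformly to $\beta s^\beta[(2-\beta)\chi-s\chi']/m_0$, where $m_0=\lim m\ge1$. This limit is at most $\beta(3-\beta)4^\beta<5/2$.

\subsection{The linearized problem}
\label{sec:4.2}

We introduce the weight
\[
w=M^2+\frac{\varrho}{M^2}\,.
\]
Since $2\beta<1$, the function $\varrho/M^2$ is increasing and bounded by $\varrho^{1-2\beta}$. Moreover, $\gamma^2|\log\eps|=1$. Therefore,
\begin{equation}
\label{w}
\sup_{s\le10}w+\int_0^{10}\!\rmd s\,\frac w\varrho\le C\,.
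\end{equation}

Let $X$ be the space of the functions $\phi\in C^1(\overline\Sigma)$ which are even in $y_1$ and satisfy $\phi(0)=0$, $\nabla\phi(0)=0$. Let $Y$ be the space of the functions $h\in L^\infty(\Sigma)$ which are even in $y_1$. We use the norms
\[
\|\phi\|_X=\sup_\Sigma M|\nabla\phi|\,,\qquad \|h\|_Y=\sup_\Sigma\frac{\varrho M}{w}|h|\,.
\]
Note that $\|h\|_{L^1(\Sigma)}\le C\|h\|_Y$ and $\|h\|_Y\le C\|h\|_{L^\infty}$. Since $M(\varrho')\ge M(\varrho)(\varrho'/\varrho)^\beta$ for $\varrho'\le\varrho$, an integration along rays gives
\begin{equation}
\label{phib}
|\phi|\le2\|\phi\|_X\frac\varrho M\le C\|\phi\|_XM\,.
\end{equation}
We denote the logarithmic potential by
\[
\mc N[h](y)=-\frac1{2\pi}\int_\Sigma\!\rmd y'\,\log|y-y'|\,h(y')\,.
\]

\begin{lemma}
\label{lem:lin}
For any $h\in Y$ there is a unique $(\phi,c_0,c_1)\in X\times\bb R^2$ such that
\begin{equation}
\label{lin}
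\phi=\mc N[P\phi+h]+c_0+c_1y_2\quad\text{in }\Sigma\,.
\end{equation}
Moreover, $\|\phi\|_X+|c_1|\le C\|h\|_Y$.
\end{lemma}

The proof is given in Appendix \ref{sec:A}.

\subsection{The nonlinear problem}
\label{sec:4.3}

We look for a vorticity of the form
\begin{equation}
\label{ansatz}
\omega_\eps=\sigma^{-2}\,r\,f(\Phi)\quad\text{in }\Sigma\,,\qquad \Phi=\psi+\phi\,,
\end{equation}
extended by zero outside $\Sigma$. The unknown is a pair $(\phi,c)$ in the set
\[
\mc K=\{(\phi,c)\in X\times\bb R\colon\|\phi\|_X+|c|\le\delta\}\,.
\]
If $\delta$ is small, Eqs.~\eqref{fb} and \eqref{phib} show that any value between $\psi(y)$ and $\Phi(y)$ equals $\hat\psi(\varrho')$ for some $\varrho'\in[\frac45\varrho,\frac54\varrho]$. Hence $f(\Phi)$ vanishes for $s\ge5$, and
\begin{equation}
\label{fPhi}
0\le f(\Phi)\le CG(\varrho)\,,\qquad |f(\Phi)-f(\psi)-P\phi|\le\frac{C\phi^2}{M\varrho^2}\le\frac{C\delta^2}{M^3}\,.
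\end{equation}
In particular $\|f(\Phi)\|_{L^1(\Sigma)}\le C$. Furthermore,
\begin{equation}
\label{dPhi}
|\nabla\Phi|\le\frac{CM}{\varrho}+\frac\delta M\le\frac{CM}{\varrho}\,.
\end{equation}

Let $\Psi$ be the stream function Eq.~\eqref{BS} of $\omega_\eps$. In the variable $y$,
\begin{equation}
\label{Psi}
\Psi(y)=\int_\Sigma\!\rmd y'\,r'S(x,x')f(\Phi(y'))\,,\qquad -\Delta\Psi+\frac\sigma r\partial_2\Psi=r^2f(\Phi)\,.
\end{equation}
It is enough to find $(\phi,c)$ such that
\begin{equation}
\label{goal}
\Phi=\Psi+\frac c{2\sigma}r^2+\text{const}\quad\text{in }\Sigma\,.
\end{equation}
Indeed, in that case we set $W_\eps=-c/\sigma$. The field $u-(W_\eps,0)$ is then tangent to the level sets of $\Phi$, on which $\omega_\eps/r$ is constant, so that $\omega_\eps$ is a traveling wave. It is smooth by elliptic regularity.

Given $(\phi,c)\in\mc K$, we define in $\Sigma$
\[
e=(r^2-1)f(\Phi)-\frac\sigma r\partial_2\Phi\,,\qquad h=f(\Phi)-f(\psi)-P\phi+e\,.
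\]
By Eqs.~\eqref{fb} and \eqref{dPhi}, $|e|\le C\sigma M/\varrho$. Since $w/(\varrho M)=M/\varrho+M^{-3}$, this bound and Eq.~\eqref{fPhi} give
\begin{equation}
\label{hb}
\|h\|_Y\le C(\delta^2+\sigma)\,.
\end{equation}

Next, we recall the expansion $F(\kappa)=-\frac12\log\kappa+\log8-2+O(\kappa\log\kappa)$ as $\kappa\to0$, which can be differentiated, see Refs.~\cite{FS,GS15}. It shows that, for $|y'|\le5$ and $y$ near $\partial\Sigma$,
\[
r'S(x,x')=-\frac1{2\pi}\log|y-y'|+k_\sigma+O(\sigma|\log\sigma|)\,,\qquad k_\sigma=\frac{\log(8/\sigma)-2}{2\pi}\,,
\]
and that the same error bound holds for the first two derivatives in $y$. Let $H$ be the harmonic function in $\Sigma$ with boundary values
\begin{equation}
\label{H}
H=\Psi-k_\sigma\int_\Sigma\!\rmd y'\,f(\Phi)-\mc N[f(\Phi)+e]+\frac{\sigma c}2\,y_2^2\quad\text{on }\partial\Sigma\,.
\end{equation}
The function $e$ is of order $\sigma$ both in $L^1(\Sigma)$ and, for $s\ge1$, pointwise. Hence the right-hand side is of order $\sigma|\log\sigma|$ in $C^{1,1/2}(\partial\Sigma)$, and so is $H$ in $C^{1,1/2}(\overline\Sigma)$. Since $H$ is even in $y_1$, we can write
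\[
H=H(0)+\partial_2H(0)\,y_2+H_2\,,\qquad H_2\in X\,.
\]
On $\Sigma_4$ we have $|H_2|\le C\sigma|\log\sigma|s^2$, and $Q$ is bounded. Therefore,
\begin{equation}
\label{Hb}
|\partial_2H(0)|+\|H_2\|_X+\|PH_2\|_Y\le C\sigma|\log\sigma|\,.
\end{equation}

Let $(\tilde\phi,c_0,c_1)$ be given by Lemma \ref{lem:lin} with source $h+PH_2$, and define
\[
\mc F(\phi,c)=\big(\tilde\phi+H_2\,,\;c_1-\partial_2H(0)\big)\,.
\]
By Eqs.~\eqref{hb} and \eqref{Hb}, the norm of $\mc F(\phi,c)$ in $X\times\bb R$ is at most $C(\delta^2+\sigma|\log\sigma|)$. Choosing first $\delta$ and then $\sigma$ small, independently of $\eps$, we get $\mc F(\mc K)\subset\mc K$. For fixed $\eps$ the norm of $X$ is equivalent to the $C^1$ norm, $\mc F$ is continuous, and its range is bounded in $C^{1,1/2}(\overline\Sigma)\times\bb R$. By the Schauder theorem $\mc F$ has a fixed point.

At a fixed point, $\phi=\mc N[P\phi+h]+H+cy_2+\text{const}$. Adding the identity $\psi=\mc N[f(\psi)]+\text{const}$, we find
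\[
\Phi=\mc N[f(\Phi)+e]+H+cy_2+\text{const}\,.
\]
Taking the Laplacian gives $-\Delta\Phi+\frac\sigma r\partial_2\Phi=r^2f(\Phi)$ in $\Sigma$. By Eq.~\eqref{H} and the identity $y_2+\frac\sigma2y_2^2=(r^2-1)/(2\sigma)$, Eq.~\eqref{goal} holds on $\partial\Sigma$. The operator $-\Delta+\frac\sigma r\partial_2$ annihilates $r^2$ and the constants. Hence Eq.~\eqref{goal} holds in $\Sigma$, by Eq.~\eqref{Psi} and the maximum principle.

\subsection{The limit $\eps\to0$}
\label{sec:4.4}

From now on $\sigma$ is fixed, and $|W_\eps|\le\delta/\sigma$. The first bound in Eq.~\eqref{ringb} follows from Eqs.~\eqref{G} and \eqref{fPhi}. By Eqs.~\eqref{fb} and \eqref{dPhi} we have $|\nabla\omega_\eps|\le CM/\varrho^3\le C\gamma\eps^{-3}$.

On compact subsets of $\Sigma\setminus\{0\}$, the gradient of $\Phi$ and all the derivatives of $f$ at the values of $\Phi$ are bounded uniformly in $\eps$. By elliptic regularity, the same is true for all the derivatives of $\omega_\eps$. Along a sequence $\eps_n\to0$ we then have $W_\eps\to W$ and $\omega_\eps\to\omega_0$ in $C^\infty_\loc(\Pi\setminus\{\zeta\})$. The function $s^{\beta-2}$ is integrable in $\Sigma$, and $\gamma\eps^2\varrho^{-4}$ has integral at most $\pi\gamma\to0$. Thus $\omega_\eps\to\omega_0$ in $L^1(\Pi)$, and $0\le\omega_0\le Cs^{\beta-2}$.

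By the Biot-Savart law, $\bs u_\eps\to\bs u_0$ pointwise outside $\mc C$, and $|\bs u_\eps|\le C(1+|\bs\xi|)^{-2}$ outside the solid torus generated by $\Sigma$. In $\Sigma$ we use Eq.~\eqref{goal}, the explicit form of $\psi$, and the bound $|\nabla_y\phi|\le\delta s^{-\beta}\le Cs^{\beta-1}$. They give
\[
u_\eps=\frac{\gamma}{\sigma r}\,\frac{(-y_2,y_1)}{\varrho^2}+v_\eps\,,\qquad |v_\eps|\le Cs^{\beta-1}\,.
\]
By dominated convergence, $v_\eps\to u_0$ in $L^2(\Sigma)$. The first term tends to zero uniformly away from $\zeta$, and
\[
\int_\Sigma\!\rmd y\,\frac{\gamma^2y_iy_j}{\varrho^4}=\pi\delta_{ij}\,\gamma^2\int_0^6\!\rmd s\,\frac{s^3}{\varrho^4}\longrightarrow\pi\delta_{ij}\,.
\]
Therefore $\bs u_\eps$ is bounded in $L^2(\bb R^3)$ and converges weakly to $\bs u_0$. Since $\rmd x=\sigma^2\rmd y$, the measures $u_\eps\otimes u_\eps\,\rmd x$ converge to $u_0\otimes u_0\,\rmd x+\pi I\delta_\zeta$. As $\rmd\bs\xi=r\,\rmd x\,\rmd\theta$, this is Eq.~\eqref{defect}.
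\qed

\section{Proof of Theorem \ref{thm:2}}
\label{sec:5}

We compute the limit of the vorticity equation in two ways. Read as a linear transport equation, it does not see the concentration of energy. Read as a quadratic equation for the velocity, it does. When $\|q_0\|_{4/3}<\infty$ the two limits can be compared, and this forces the concentration to vanish.

Throughout the section we assume Eq.~\eqref{data} and $\nu_n\to0$, and we fix a limit point $\bs u$ together with the corresponding subsequence.

\subsection{The transport equation}
\label{sec:5.1}

Let $\mc T_n(t)$ be the solution operator of Eq.~\eqref{qeq}, regarded as a linear equation for $q$ with $u=u^n$ and $\nu=\nu_n$. It preserves positivity and is a contraction in each norm $\|\cdot\|_p$, $1\le p\le\infty$, see Refs.~\cite{UY,FS}. For $g\in C_c^\infty(\Pi)$ we can write
\begin{equation}
\label{split}
q^n(t)=\mc T_n(t)g+\mc T_n(t)(q^n_0-g)\,.
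\end{equation}
The first term is bounded by $\|g\|_\infty$, and the $\|\cdot\|_1$ norm of the second one is at most $\|q_0^n-g\|_1$. Hence, by Eq.~\eqref{data}, the sequence $\omega^n(t)$ is equi-integrable on compact subsets of $\Pi$.

The field $u^n(t)$ is bounded in $L^2_\loc(\Pi)$, its curl is bounded in $L^1(\Pi)$, and its divergence $-u^n_r/r$ is bounded in $L^2_\loc(\Pi)$. It is therefore precompact in $L^1_\loc(\Pi)$. By dominated convergence in time, $u^n\to u$ in $L^1_\loc(\Pi\times[0,\infty))$.

\begin{lemma}
\label{lem:tr}
Suppose that $\|q_0\|_p<\infty$ for some $p\in(1,4/3]$. Then $\|q(t)\|_p\le\|q_0\|_p$, $u\in L^\infty_tW^{1,p}_\loc(\Pi)$, and $\bs u$ is a renormalized solution. If $p=4/3$ then, in the sense of distributions in $\Pi\times(0,\infty)$,
\begin{equation}
\label{tr}
\partial_t\omega+\nabla\cdot(u\,\omega)=0\,.
\end{equation}
\end{lemma}

\begin{proof}
Choose $g_k\in C_c^\infty(\Pi)$ converging to $q_0$ both in $\|\cdot\|_1$ and in $\|\cdot\|_p$. Along a diagonal subsequence, $\mc T_n(\cdot)g_k$ converges weakly-$*$ in $L^\infty$ to some $q_k$, for every $k$. Since $u^n\to u$ in $L^1_\loc$ and $\nu_n\to0$,
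\begin{equation}
\label{qk}
\partial_t(rq_k)+\nabla\cdot(ruq_k)=0\,,\qquad q_k(0)=g_k\,.
\end{equation}
By contractivity, Eq.~\eqref{split}, and lower semicontinuity, for almost every $t$ we have $\|q_k(t)\|_p\le\|g_k\|_p$ and
\[
\|q_k(t)-q_l(t)\|_p\le\|g_k-g_l\|_p\,,\qquad \|q(t)-q_k(t)\|_1\le\|q_0-g_k\|_1\,.
\]
Thus $q_k\to q$ in both norms, uniformly in time. In particular $\|q(t)\|_p\le\|q_0\|_p$, for all $t$ by weak continuity. The interior estimates for curl and divergence then give $u\in L^\infty_tW^{1,p}_\loc(\Pi)$.

By the commutator lemma of Ref.~\cite{DL}, a bounded distributional solution of a transport equation whose field is in $L^1_tW^{1,1}_\loc$ is renormalized. This applies to $q_k$, and the property passes to the limit $k\to\infty$. If $p=4/3$ then $u\in L^\infty_tL^4_\loc$ by the Sobolev embedding. Hence $uq_k\to uq$ in $L^1_\loc$, and Eq.~\eqref{tr} follows from Eq.~\eqref{qk}.
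\end{proof}

\subsection{The defect of energy}
\label{sec:5.2}

For a field $u\in L^2_\loc(\Pi)$ we define the distributions
\begin{equation}
\label{J}
\begin{split}
J_z(u)&=\partial_z(u_zu_r)+\frac12\partial_r(u_r^2-u_z^2)+\frac{u_r^2}r\,,\\
J_r(u)&=\frac12\partial_z(u_r^2-u_z^2)-\partial_r(u_zu_r)-\frac{u_zu_r}r\,.
\end{split}
\end{equation}
If $u\in W^{1,4/3}_\loc(\Pi)$ and $\nabla\cdot(ru)=0$, the product rule gives $J(u)=u\,\omega$.

Passing to a further subsequence, we may assume that $\frac12|u^n-u|^2\,\rmd x\,\rmd t$ converges weakly to a measure $\mu\ge0$ on $\Pi\times[0,\infty)$. By the energy bound, $\int_{\{t\le T\}}r\,\rmd\mu\le CT$ for every $T\ge0$. The next lemma is the computation which underlies the alternative of Ref.~\cite{De92}.

\begin{lemma}
\label{lem:def}
In the sense of distributions in $\Pi\times(0,\infty)$,
\begin{equation}
\label{omdef}
\partial_t\omega+\nabla\cdot J(u)+\partial_z(\mu/r)=0\,.
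\end{equation}
\end{lemma}

\begin{proof}
We use the following planar result, see Refs.~\cite{De91,VW,Sch}. Let $g_n$ be an equi-integrable sequence, supported in a fixed compact subset of $\bb R^2$, and suppose that $v^n=\nabla^\perp\Delta^{-1}g_n$ converges weakly to $v$ in $L^2_\loc$. Then $v^n_1v^n_2\to v_1v_2$ and $(v_1^n)^2-(v_2^n)^2\to v_1^2-v_2^2$ in the sense of distributions.

Fix $t$ and $\eta\in C_c^\infty(\Pi)$, and let $g_n$ be the curl of $\eta u^n(t)$, which is equi-integrable. The difference $\eta u^n(t)-v^n=\nabla\Delta^{-1}\nabla\cdot(\eta u^n(t))$ is bounded in $H^1_\loc$, so it converges strongly in $L^2_\loc$. Therefore $u^n_zu^n_r$ and $(u_r^n)^2-(u_z^n)^2$ converge to $u_zu_r$ and $u_r^2-u_z^2$. This holds for each $t$, and hence in space-time by dominated convergence. Since $|u^n|^2\rightharpoonup|u|^2+2\mu$, it follows that $(u^n_r)^2\rightharpoonup u_r^2+\mu$. Thus $u^n\omega^n=J(u^n)\to J(u)+(\mu/r,0)$, and we can pass to the limit in Eq.~\eqref{omeq}.
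\end{proof}

It remains to exclude a concentration on the axis. This is done by the following lemma, which is a version of the main result of Ref.~\cite{JX}. We prove it in Appendix \ref{sec:B} under our hypotheses.

\begin{lemma}
\label{lem:axis}
If $\mu=0$ then $\bs u^n\to\bs u$ in $L^2_\loc(\bb R^3\times[0,\infty))$, and $\bs u$ is a weak solution of the Euler equations.
\end{lemma}

We can now prove Theorem \ref{thm:2}. If $\|q_0\|_{4/3}<\infty$, Lemma \ref{lem:tr} gives $J(u)=u\,\omega$ and Eq.~\eqref{tr}. Comparing with Eq.~\eqref{omdef}, we obtain $\partial_z\mu=0$. The measure $r\mu$ is then invariant under translations in $z$. Since it is finite on bounded time intervals, it vanishes, and Lemma \ref{lem:axis} applies. The argument works for any subsequence, so the whole sequence defining $\bs u$ converges strongly.
\qed

\section{Proof of Theorem \ref{thm:1}}
\label{sec:6}

Choose $\beta\in(0,1/2)$ such that $p(2-\beta)<2$, and let $\omega_0^n=\omega_{\eps_n}$ be given by Theorem \ref{thm:3}. Then Eq.~\eqref{data} holds, and $\omega_0\in L^p(\Pi)$ because $\omega_0\le Cs^{\beta-2}$. We write $\gamma_n=|\log\eps_n|^{-1/2}$.

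We shall use the standard energy estimate for two smooth solutions $\bs v$, $\bs v'$ of Eq.~\eqref{NS} with viscosities $\nu>0$ and $\nu'\ge0$,
\begin{equation}
\label{rel}
\frac{\rmd}{\rmd t}\|\bs v-\bs v'\|_{L^2}^2\le2\|\nabla\bs v'\|_{L^\infty}\|\bs v-\bs v'\|_{L^2}^2+\frac{(\nu-\nu')^2}{2\nu}\|\nabla\bs v'\|_{L^2}^2\,.
\end{equation}

\smallskip\noindent
\textit{Proof of} (a). Let $\bs U^n(\bs\xi,t)=\bs u_{\eps_n}(\bs\xi-W_{\eps_n}t\bs e_z)$ be the solution with zero viscosity. Its vorticity is supported in a set of bounded diameter and has $C^1$ norm at most $C\gamma_n\eps_n^{-3}$. Hence $\nabla\bs U^n$ obeys the same bound in $L^2$ and in $L^\infty$. By Eq.~\eqref{rel},
\[
\|\bs u^n(t)-\bs U^n(t)\|_{L^2}^2\le C\nu_n\,t\,\eps_n^{-6}\exp\big(C\gamma_n\eps_n^{-3}t\big)\,.
\]
Since $\gamma_n\to0$ and $\nu_n\le\exp(-\eps_n^{-3})$, the right-hand side tends to zero for every $t$. The only limit point is thus $\bs u=\bs u_0(\bs\xi-Wt\bs e_z)$.

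For a divergence free test field $\bs\varphi$ we have
\[
(I-\bs e_\theta\otimes\bs e_\theta):\nabla\bs\varphi=-\frac{\varphi_r+\partial_\theta\varphi_\theta}r\,.
\]
Passing to the limit in $\mc E(\bs U^n,\bs\varphi)=0$ by means of Eq.~\eqref{defect}, we obtain
\[
\mc E(\bs u,\bs\varphi)=\pi\int\!\rmd t\int_0^{2\pi}\!\rmd\theta\,\varphi_r(Wt,1,\theta,t)\,,
\]
which is Eq.~\eqref{force}. The right-hand side is not zero if, for example, $\bs\varphi=\nabla\wedge(\eta\,\bs e_\theta)$, where $\eta\in C_c^\infty(\Pi\times(0,\infty))$ is such that $\int\rmd t\,\partial_z\eta(Wt,1,t)\ne0$.

\smallskip\noindent
\textit{Proof of} (b). By Eq.~\eqref{ringb} we can write $q_0^n=g_n+g_n'$, with $\|g_n\|_p\le C$ and $\|g_n'\|_1\le C\gamma_n$. Fix $t>0$ and $\eta\in C_c^\infty(\Pi)$. The sequence $\eta r\,\mc T_n(t)g_n$ is bounded in $L^p$, hence precompact in $H^{-1}(\bb R^2)$.

For the other term we use Nash's argument, as in Ref.~\cite{FS}. The solutions of the linear equation Eq.~\eqref{qeq} satisfy $\frac{\rmd}{\rmd t}\|q\|_2^2\le-2\nu\|\nabla q\|_2^2$. Together with the Nash inequality in $\bb R^3$ and the contractivity in $\|\cdot\|_1$, this gives
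\[
\|\mc T_n(t)g_n'\|_2\le C(\nu_nt)^{-3/4}\|g_n'\|_1\,.
\]
Let $a_n=\eta r\,\mc T_n(t)g_n'$. Splitting its Fourier transform at the frequency $\Lambda=(\nu_nt)^{-1}$, for $n$ large we get
\[
\|a_n\|_{H^{-1}}^2\le C\|a_n\|_{L^1}^2\log\Lambda+C\Lambda^{-2}\|a_n\|_{L^2}^2\le C\,\frac{1+|\log(\nu_nt)|}{|\log\eps_n|}\longrightarrow0\,.
\]
Thus the curl of $u^n(t)$ is precompact in $H^{-1}_\loc(\Pi)$. So is its divergence, which is bounded in $L^2_\loc(\Pi)$. It follows that $u^n(t)$ is precompact in $L^2_\loc(\Pi)$ for each $t>0$. By dominated convergence $\mu=0$ for any limit point, and Lemma \ref{lem:axis} applies.

\smallskip\noindent
\textit{Proof of} (c). By Lemma \ref{lem:tr}, every limit point is a renormalized solution and satisfies the bound on $\|q(t)\|_p$. Let $\nu_n^-=\exp(-\eps_n^{-3})$ and $\nu_n^+=|\log\eps_n|^{-1}$. Passing to a subsequence, the solutions with viscosities $\nu_n^\pm$ converge to limit points $\bs u^\pm$. By (a) and (b), $\bs u^+$ is a weak solution and $\bs u^-$ is not. Hence there are $t_*>0$ and $\bs\varphi\in L^2(\bb R^3)$ such that the numbers $\ell^\pm=\int\rmd\bs\xi\,\bs u^\pm(t_*)\cdot\bs\varphi$ are different.

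For fixed $n$, Eq.~\eqref{rel} shows that $\int\rmd\bs\xi\,\bs u^n(t_*)\cdot\bs\varphi$ is a continuous function of the viscosity. Let $\ell$ lie strictly between $\ell^-$ and $\ell^+$. For $n$ large there is then $\nu_n\in(\nu_n^-,\nu_n^+)$ at which this function equals $\ell$. Any corresponding limit point satisfies $\int\rmd\bs\xi\,\bs u(t_*)\cdot\bs\varphi=\ell$, so different values of $\ell$ give different limit points.
\qed

\appendix

\section{Proof of Lemma \ref{lem:lin}}
\label{sec:A}

The map $(\phi,c_0,c_1)\mapsto\phi-c_0-c_1y_2$ is an isomorphism of $X\times\bb R^2$ onto the functions in $C^1(\overline\Sigma)$ which are even in $y_1$, and $\phi\mapsto\mc N[P\phi]$ is compact. By the Fredholm alternative it suffices to prove the a priori estimate. We may assume $\|h\|_Y\le1$.

We extend $h$ by zero and $\phi$ by Eq.~\eqref{lin} to the whole plane. Then $\phi\in C^1\cap H^2_\loc$ and $-\Delta\phi-P\phi=h$. Let $y=s(\cos\vartheta,\sin\vartheta)$, and denote by a dot the derivative with respect to $\tau=\log s$. By evenness in $y_1$,
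\[
\phi=\phi_0(s)+\phi_1(s)\sin\vartheta+\phi_2(s,\vartheta)\,,
\]
where $\phi_2$ contains only angular modes of order at least two. We decompose $h$ in the same way. We shall bound each component by a multiple of
\[
b=\varrho/M\,.
\]
Let $k=\beta\varrho^\beta/M$, which is increasing and takes values in $(0,1/2)$. We have $\dot\varrho=\alpha\varrho$ and $\dot\alpha=2\alpha(1-\alpha)$. Therefore,
\begin{equation}
\label{bdot}
\frac{\dot b}b=\alpha(1-k)\,,\qquad \frac{\ddot b}b=\dot\alpha(1-k)-\alpha\dot k+\alpha^2(1-k)^2\le2\alpha-\alpha^2\le1\,.
\end{equation}
Furthermore, by Eq.~\eqref{w},
\begin{equation}
\label{s2h}
s^2|h|\le C\alpha b\,.
\end{equation}

\smallskip\noindent
\textit{The radial mode.} We have $\ddot\phi_0+Q\phi_0=-s^2h_0$. The function $E=(\dot\phi_0^2+\frac49\phi_0^2)^{1/2}$ is $O(s)$ as $s\to0$, and $|\phi_0\dot\phi_0|\le\frac34E^2$. Hence
\[
\dot E\le\frac34\Big|\frac49-Q\Big|E+s^2|h_0|\le\Big(\frac13+\Big(Q-\frac89\Big)_+\Big)E+C\alpha b\,.
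\]
By Eq.~\eqref{Q} and the identity $\int\rmd\tau\,\alpha(1-\alpha)=1/2$, the integral of $(Q-\frac89)_+$ in $\tau$ is bounded. The logarithmic derivative of $\alpha b$ is $2(1-\alpha)+\alpha(1-k)\ge1/2$. The Gronwall inequality then gives
\[
E(\tau)\le C\int_{-\infty}^\tau\!\rmd\tau'\,\mathrm e^{(\tau-\tau')/3}(\alpha b)(\tau')\le C(\alpha b)(\tau)\,,
\]
so that $|\phi_0|\le Cb$.

\smallskip\noindent
\textit{The first mode.} We have $\phi_1''+\phi_1'/s-\phi_1/s^2+P\phi_1=-h_1$. Differentiating the equation $-\Delta\psi=f(\psi)$ shows that $v=m/s>0$ solves the homogeneous equation. As $s\to0$, $v/s$ has a positive limit, while $\phi_1=o(s)$ and $\phi_1'=o(1)$. Therefore,
\[
sv^2\Big(\frac{\phi_1}v\Big)'=-\int_0^s\!\rmd s'\,m\,h_1\,,\qquad \frac{\phi_1}v(0)=0\,.
\]
Let $s\le10$. By Eq.~\eqref{m}, $|mh_1|\le C\alpha w/\varrho$. By Eq.~\eqref{w}, the integral is bounded by $C\min\{1,s^3/\eps^3\}\le Cs^3/\varrho^3$. On the other hand, $sv^2\ge C^{-1}s^3M^2/\varrho^4$. Hence $|(\phi_1/v)'|\le C\varrho/M^2$. Since $\varrho/M^2$ is increasing,
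\[
|\phi_1|\le Cvs\frac\varrho{M^2}=Cm\frac{\varrho}{M^2}\le Cb\,.
\]

\smallskip\noindent
\textit{The higher modes.} Let $N(\tau)$ be the norm of $\phi_2$ in $L^2(\rmd\vartheta)$. It tends to zero as $\tau\to-\infty$ by continuity of $\phi$. It also tends to zero as $\tau\to+\infty$, by Eq.~\eqref{lin}, because $P\phi+h$ has compact support. Where $N>0$, the equation for $\phi_2$, the Cauchy-Schwarz inequality, and Eq.~\eqref{s2h} give
\[
\ddot N\ge(4-Q)N-C_1b
\]
for some constant $C_1$. By Eqs.~\eqref{Q} and \eqref{bdot}, for $\varrho\le1$ we have
\[
Q+\frac{\ddot b}b\le\frac{43}4\alpha-9\alpha^2<\frac72\,,
\]
while $Q+\ddot b/b\le7/2$ for $\varrho\ge1$. Thus $\ddot b\le(4-Q)b-b/2$ everywhere. It follows that $D=N-2C_1b$ satisfies $\ddot D\ge(4-Q)D>0$ wherever $D>0$. Since $b$ is bounded away from zero, $D$ is negative for $|\tau|$ large. Hence $D$ cannot be positive anywhere, and $N\le2C_1b$.

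\smallskip\noindent
\textit{Conclusion.} We have shown that the norm of $\phi(s,\cdot)$ in $L^2(\rmd\vartheta)$ is at most $Cb$ for $s\le10$. Let $y\in\overline\Sigma$ and consider the disk of center $y$ and radius $\varrho(y)/2$. On this disk $\varrho$ and $M$ are comparable with their values at $y$, the mean square of $\phi$ is at most $Cb^2$, and $\varrho^2P\le C$. The interior gradient estimate for $-\Delta\phi-P\phi=h$ gives
\[
|\nabla\phi(y)|\le C\Big(\frac b\varrho+\varrho\,\frac{1}{\varrho M}\Big)\le\frac CM\,,
\]
that is, $\|\phi\|_X\le C$.

Finally, $|P\phi+h|\le C/(\varrho M)\le Cs^{-1-\beta}$. Hence $\mc N[P\phi+h]$ is bounded by $C$ on $\partial\Sigma$, as is $\phi$. Evaluating Eq.~\eqref{lin} at $y=(0,\pm6)$, we obtain $|c_1|\le C$.
\qed

\section{Proof of Lemma \ref{lem:axis}}
\label{sec:B}

We first recall the estimate of Ref.~\cite{CI}: for each $T>0$, uniformly in $n$,
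\begin{equation}
\label{CI}
\int_0^T\!\rmd t\int\!\frac{\rmd\bs\xi}{1+z^2}\Big(\frac{u^n_r}r\Big)^2\le C\,.
\end{equation}
To prove it, let $a(z)=\arctan z$, so that $|a''|\le a'\le1$. Omitting the index $n$, Eqs.~\eqref{omeq} and \eqref{J} give
\[
\begin{split}
\frac{\rmd}{\rmd t}\int\!\rmd x\,a\,\omega&=\int\!\rmd x\,\Big(a'\frac{u_r^2}r-a''u_zu_r\Big)+\frac12\int\!\rmd z\,a'\,u_z(z,0,t)^2\\
&\quad+\nu\int\!\rmd x\,a''\omega-2\nu\int\!\rmd z\,a\,q(z,0,t)\,.
\end{split}
\]
We have $|a''u_zu_r|\le\frac12a'u_r^2/r+\frac12ru_z^2$, and the last quantity is controlled by the energy. A non-negative solution $g$ of the linear equation Eq.~\eqref{qeq} satisfies $\frac{\rmd}{\rmd t}\|g\|_1=-2\nu\int\rmd z\,g(z,0,t)$. Applying this to a smooth non-negative majorant of $|q_0^n|$, we see that $\nu\int_0^T\rmd t\int\rmd z\,|q(z,0,t)|\le C$. Since $\omega$ is bounded in $L^1(\Pi)$, an integration in time gives Eq.~\eqref{CI}. By lower semicontinuity the same bound holds for the limit $u_r$.

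Suppose now that $\mu=0$, and let $\lambda$ be a weak limit of $|\bs u^n-\bs u|^2\,\rmd\bs\xi\,\rmd t$ along a subsequence. This measure is supported on the axis, and its mass on $\{t\le T\}$ is at most $CT$. By Eq.~\eqref{CI} the radial component does not contribute to it. Hence $\bs u^n\otimes\bs u^n\rightharpoonup\bs u\otimes\bs u+\lambda\,\bs e_z\otimes\bs e_z$, and the limit of Eq.~\eqref{NS} reads
\begin{equation}
\label{lam}
\mc E(\bs u,\bs\varphi)+\int\!\rmd\lambda\,\partial_z\varphi_z=0
\end{equation}
for every divergence free test field $\bs\varphi$.

Let $\eta\in C_c^\infty(\bb R\times(0,\infty))$. Let $\Theta\in C_c^\infty([0,1))$ be equal to $1$ near the origin and such that $\int_0^1\rmd\rho\,\rho\,\Theta(\rho)=0$. For $d>0$ we choose
\[
\varphi_z=\eta(z,t)\,\Theta(r/d)\,,\qquad \varphi_r=-\frac{\partial_z\eta(z,t)}r\int_0^r\!\rmd\rho\,\rho\,\Theta(\rho/d)\,,\qquad \varphi_\theta=0\,.
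\]
This field is smooth, divergence free, and supported in $\{r\le d\}$. All its first derivatives are bounded uniformly in $d$, except $\partial_r\varphi_z$, which is bounded by $C/r$ and multiplies $u_zu_r$ in $\mc E$. By Eq.~\eqref{CI} the function $u_zu_r/r$ is locally integrable, so $\mc E(\bs u,\bs\varphi)\to0$ as $d\to0$. Then Eq.~\eqref{lam} gives $\int\rmd\lambda\,\partial_z\eta=0$. Thus $\lambda$ is invariant under translations in $z$, and it vanishes because it is finite on bounded time intervals. The convergence is therefore strong, and Eq.~\eqref{lam} states that $\bs u$ is a weak solution.
\qed

\begin{thebibliography}{99}

\bibitem{BCM00} Benedetto, D., Caglioti, E., Marchioro, C.: On the motion of a vortex ring with a sharply concentrated vorticity. Math. Meth. Appl. Sci. \textbf{23}, 147--168 (2000)

\bibitem{BCK} Bru\`e, E., Colombo, M., Kumar, A.: Flexibility of two-dimensional Euler flows with integrable vorticity. Preprint arXiv:2408.07934 (2024)

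\bibitem{BruMar} Brunelli, E., Marchioro, C.: Vanishing viscosity limit for a smoke ring with concentrated vorticity. J. Math. Fluid Mech. \textbf{13}, 421--428 (2011)

\bibitem{BCMe} Butt\`a, P., Cavallaro, G., Marchioro, C.: Global time evolution of concentrated vortex rings. Z. Angew. Math. Phys. \textbf{73}, Article number 70 (2022)

\bibitem{BCMv} Butt\`a, P., Cavallaro, G., Marchioro, C.: Vanishing viscosity limit for concentrated vortex rings. arXiv:2209.02666 (2022)

\bibitem{CI} Chae, D., Imanuvilov, O.Yu.: Existence of axisymmetric weak solutions of the 3-D Euler equations for near-vortex-sheet initial data. Electron. J. Differential Equations \textbf{1998}, No. 26 (1998)

\bibitem{De91} Delort, J.-M.: Existence de nappes de tourbillon en dimension deux. J. Amer. Math. Soc. \textbf{4}, 553--586 (1991)

\bibitem{De92} Delort, J.-M.: Une remarque sur le probl\`eme des nappes de tourbillon axisym\'etriques sur $\bb R^3$. J. Funct. Anal. \textbf{108}, 274--295 (1992)

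\bibitem{DL} DiPerna, R.J., Lions, P.-L.: Ordinary differential equations, transport theory and Sobolev spaces. Invent. Math. \textbf{98}, 511--547 (1989)

\bibitem{DM87} DiPerna, R.J., Majda, A.J.: Concentrations in regularizations for 2-D incompressible flow. Comm. Pure Appl. Math. \textbf{40}, 301--345 (1987)

\bibitem{FS} Feng, H., \v{S}ver\'ak, V.: On the Cauchy problem for axi-symmetric vortex rings. Arch. Ration. Mech. Anal. \textbf{215}, 89--123 (2015)

\bibitem{Fr70} Fraenkel, L.E.: On steady vortex rings of small cross-section in an ideal fluid. Proc. Roy. Soc. Lond. A \textbf{316}, 29--62 (1970)

\bibitem{GS15} Gallay, T., \v{S}ver\'ak, V.: Remarks on the Cauchy problem for the axisymmetric Navier-Stokes equations. Confluentes Math. \textbf{7}, 67--92 (2015)

\bibitem{GS24} Gallay, T., \v{S}ver\'ak, V.: Vanishing viscosity limit for axisymmetric vortex rings. Invent. Math. \textbf{237}, 275--348 (2024)

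\bibitem{GJZ} Guo, D., Jeong, I.-J., Zhao, L.: Global dynamics of a single vortex ring. Preprint arXiv:2602.20131 (2026)

\bibitem{JWY} Jiu, Q., Wu, J., Yang, W.: Viscous approximation and weak solutions of the 3D axisymmetric Euler equations. Math. Meth. Appl. Sci. \textbf{38}, 548--558 (2015)

\bibitem{JX} Jiu, Q., Xin, Z.: On strong convergence to 3-D axisymmetric vortex sheets. J. Differential Equations \textbf{223}, 33--50 (2006)

\bibitem{Lad} Ladyzhenskaya, O.A.: Unique solvability in the large of a three-dimensional Cauchy problem for the Navier-Stokes equations in the presence of axial symmetry. Zap. Nauchn. Sem. LOMI \textbf{7}, 155--177 (1968)

\bibitem{Maj} Majda, A.J.: Remarks on weak solutions for vortex sheets with a distinguished sign. Indiana Univ. Math. J. \textbf{42}, 921--939 (1993)

\bibitem{NS} Nobili, C., Seis, C.: Renormalization and energy conservation for axisymmetric fluid flows. Math. Ann. \textbf{382}, 1--36 (2022)

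\bibitem{Sch} Schochet, S.: The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation. Comm. Partial Differential Equations \textbf{20}, 1077--1104 (1995)

\bibitem{Sha} Shafranov, V.D.: Plasma equilibrium in a magnetic field. In: Reviews of Plasma Physics, vol.~2, pp.~103--151. Consultants Bureau, New York, 1966

\bibitem{UY} Ukhovskii, M., Yudovitch, V.: Axially symmetric flows of ideal and viscous fluids filling the whole space. J. Appl. Math. Mech. \textbf{32}, 52--69 (1968)

\bibitem{VW} Vecchi, I., Wu, S.: On $L^1$-vorticity for 2-D incompressible flow. Manuscripta Math. \textbf{78}, 403--412 (1993)

\bibitem{Vis} Vishik, M.: Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid. Parts I and II. Preprints arXiv:1805.09426, arXiv:1805.09440 (2018)

\end{thebibliography}
\end{document}
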